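\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{subsec}[lemma]{}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Br}{Br}
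\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rank}

\title{The Zariski problem for tori split by abelian $p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Voskresenski\u\i\ conjectured that a stably rational algebraic torus is rational.
We prove this, over an arbitrary field, for all tori split by an abelian extension
of prime exponent or of exponent $4$, $8$ or $9$.
For a multiquadratic extension we prove more: two toric varieties of the same dimension
split by it are birational as soon as they are stably birational, whether or not they
have rational points. This gives a complete birational classification of tori with
multiquadratic splitting field.
For an arbitrary abelian $p$-extension of exponent $e$, we show that $\varphi(e)$ extra
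variables make any stably rational torus rational, regardless of its dimension.

\medskip\noindent
2020 Mathematics Subject Classification: 14E08, 20G15, 20C10.

\noindent
Keywords and Phrases: Algebraic torus, stable rationality, Zariski problem,
flasque lattice, Cayley group.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $k$ be a field of any characteristic. Two $k$-varieties $X$ and $Y$ are
\emph{stably birational} if $X\times\A^r$ is birational to $Y\times\A^s$ for some $r,s\ge0$.
The \emph{Zariski problem} for a class of varieties asks whether stably birational members
of the same dimension are birational. The case where one of the two varieties is an affine
space and the other is a torus is the subject of Voskresenski\u\i's conjecture:
\emph{a stably rational $k$-torus is $k$-rational}; see \cite{Vo,FvG}.
A torus acts trivially on itself by conjugation, so in the language of \cite{LPR} the
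conjecture says that a stably Cayley torus is Cayley.

The stable theory is governed by lattices. This is what made it possible to classify
stably Cayley semisimple groups in \cite{LPR,BKLR,BK}.
Let $T$ be a $k$-torus split by a finite Galois extension $L/k$ with group $\Gamma$.
Its character lattice $M$ has a \emph{flasque resolution} $0\to M\to P\to F\to0$. Here $P$ is a
permutation $\Gamma$-lattice and $F$ is a flasque one, that is, $\Ext^1_\Gamma(F,P')=0$
for all permutation lattices $P'$; see \cite[\S1]{CTS}.
We call $F$ a \emph{flasque lattice of $T$}.
The following result is due to Voskresenski\u\i\ and to Endo and Miyata.

\begin{theorem}[{see \cite[\S4]{Vo}, \cite[\S2]{CTS}}]\label{thm:stable}
Let $T_1$ and $T_2$ be $k$-tori split by $L$, with flasque lattices $F_1$ and $F_2$.
Then $T_1$ and $T_2$ are stably birational if and only if
$F_1\oplus P'\simeq F_2\oplus P''$ for some permutation lattices $P'$ and $P''$.
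\end{theorem}

Much less is known without stabilization.
Voskresenski\u\i's conjecture holds in dimension~$2$ \cite{Vo}, in dimension~$3$ \cite{Ku87},
and in dimension~$4$ with two possible exceptions \cite{Le}.
Klyachko \cite{Kl} proved it when $\Gamma$ is cyclic and $|\Gamma|$ has at most two prime
divisors; see also \cite{FvG}. Kunyavski\u\i\ \cite{Ku78} treated tori with biquadratic
splitting field, and Lenstra \cite{Len} treated the tori arising in Noether's problem for
abelian groups. As far as we know, the conjecture has not been proved for all tori with a
given non-cyclic abelian splitting group of order greater than $4$. The lattices over such
a group admit no useful classification, so one cannot proceed case by case.

In this paper we take $\Gamma$ to be an abelian $p$-group of arbitrary rank.
Let $e$ be its exponent, let $\zeta_e$ be a primitive $e$-th root of unity, and set
\[
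\nu(e)=\begin{cases}
0&\text{if $e$ is a prime or $e\in\{1,4,8,9\}$,}\\
\varphi(e)&\text{otherwise,}
\end{cases}
\]
where $\varphi$ is Euler's function.

\begin{theorem}\label{thm:rational}
Let $T$ be a stably rational $k$-torus split by an abelian $p$-extension of exponent $e$.
Then $T\times\A^{\nu(e)}$ is rational.
In particular, if $e$ is a prime or one of the numbers $4$, $8$, $9$, then $T$ is rational.
\end{theorem}

We deduce Theorem~\ref{thm:rational} from a cancellation theorem for torsors under tori,
or equivalently, for toric varieties which need not have a rational point.
Its statement involves the Steinitz class $\st(M)$ of a $\Gamma$-lattice $M$, defined in
Subsection~\ref{subsec:st}. This class vanishes for every $M$ if $\Z[\zeta_e]$ is a
principal ideal domain.

\begin{theorem}\label{thm:cancel}
Let $L/k$ be an abelian $p$-extension of exponent $e$.
For $i=1,2$ let $X_i$ be a torsor under a $k$-torus which is split by $L$ and has character
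lattice $M_i$. Assume that $X_1$ and $X_2$ are stably birational and of the same dimension,
and that $\st(M_1)=0$.
Then $X_1\times\A^{\nu(e)}$ is birational to $X_2\times\A^{\nu(e)}$.

In particular, $X_1$ is birational to $X_2$, with no condition on $M_1$, if
\begin{equation}\label{eq:list}
e\in\{1,2,3,4,5,7,8,9,11,13,17,19\}.
\end{equation}
\end{theorem}

Thus the Zariski problem has a positive solution for all toric varieties split by a
multiquadratic extension. Special cases were known for Severi--Brauer varieties
(Roquette \cite{Ro}), for products of conics (Koll\'ar \cite{Ko}), and for products of
Severi--Brauer surfaces (Hogadi \cite{Ho}); see Corollary~\ref{cor:SB}.
For tori we obtain a complete set of birational invariants.

\begin{theorem}\label{thm:class}
Let $L/k$ be an abelian $p$-extension whose exponent is as in \eqref{eq:list}.
Let $T_1$ and $T_2$ be $k$-tori split by $L$, with flasque lattices $F_1$ and $F_2$.
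Then the following conditions are equivalent:
\begin{enumerate}
\item[\upshape(a)] $T_1$ and $T_2$ are birational;
\item[\upshape(b)] $\dim T_1=\dim T_2$, and
$(F_1\oplus P')\otimes\Z_p\simeq(F_2\oplus P'')\otimes\Z_p$
for some permutation lattices $P'$ and $P''$.
\end{enumerate}
Moreover, $T_1$ is rational if and only if $F_1$ is a direct summand of a permutation lattice.
\end{theorem}

For infinite $k$, the last condition on $F_1$ means that $T_1$ is retract rational
\cite[Theorem~3.14]{Sa}. So for these tori rationality, stable rationality and retract
rationality coincide.

The hypotheses on $\Gamma$ are used in an essential way. We prove nothing for non-abelian
groups or for groups whose order is not a prime power. In particular, the rationality of the
torus $T_{30}$ discussed in \cite{Ku07} is not decided here. We also do not know whether the
extra variables are needed for $e=16$.

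The idea of the proof is as follows. A torus with flasque lattice $F$ is given by a system of
generators of $F$, each with a prescribed stabilizer, and its dimension is determined by the
sum of the indices of these stabilizers. The group ring of $\Gamma$ is local at $p$. Hence,
locally at $p$, one passes from any system of generators to a cheapest one by exchanging one
generator at a time, without ever increasing the dimension. We realize each exchange by an
isogeny of degree prime to $p$ and a birational map. We then replace the isogenies, too, by
birational maps.

Section~\ref{sec:prelim} fixes the notation and collects standard facts.
Section~\ref{sec:isog} deals with isogenies, and Section~\ref{sec:exchange} with the exchange
of a generator. In Section~\ref{sec:proof} we combine the two and prove
Theorem~\ref{thm:cancel}. Section~\ref{sec:applications} contains the proofs of
Theorems~\ref{thm:rational} and~\ref{thm:class} and two applications.
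Appendix~\ref{app} supplies the computation with cyclotomic units that accounts for the
exponents $p$, $4$, $8$ and $9$.

\section{Preliminaries on torsors and on Steinitz classes}\label{sec:prelim}

From now on $\Gamma=\Gal(L/k)$ is an abelian $p$-group of exponent $e$, and $\nu=\nu(e)$.
For $k$-varieties $X$ and $Y$ we write $X\sim Y$ if they are birational, and
\[
X\approx Y\quad\text{if}\quad X\times\A^\nu\sim Y\times\A^\nu.
\]
The relation $\approx$ is an equivalence relation, and it is preserved under multiplication
by $\A^r$. Homomorphisms of $\Gamma$-modules are assumed to be equivariant.

\begin{subsec}
Let $K$ be a field on which $\Gamma$ acts faithfully, let $M$ be a $\Gamma$-lattice, and let
$\xi\in\Ext^1_\Gamma(M,K^\times)$ be the class of an extension
\[
1\to K^\times\to\cE\to M\to0 .
\]
We denote by $K[M,\xi]$ the quotient of the group algebra $K[\cE]$ obtained by identifying the
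subgroup $K^\times$ of $\cE$ with the scalars. This is a Laurent polynomial ring over $K$ with a
semilinear action of $\Gamma$. We call the elements of $\cE$ its \emph{monomials}, and we denote
its field of fractions by $K(M,\xi)$. Up to an equivariant $K$-isomorphism, this field depends
only on the isomorphism class of $(M,\xi)$.

When $K=L$, we call $(M,\xi)$ a \emph{pair} and set
\[
X(M,\xi)=\Spec L[M,\xi]^\Gamma .
\]
Then $T_M:=X(M,0)$ is the torus with character lattice $M$, and $X(M,\xi)$ is a torsor under
$T_M$. Every torsor $X$ under $T_M$ has this form: it has an $L$-point by Hilbert's Theorem~90,
and one takes $\cE=L[X]^\times$. Two such torsors are birational if and only if the
corresponding fields $L(M,\xi)$ are equivariantly isomorphic over $L$.

By Shapiro's lemma and Hilbert's Theorem~90, for a permutation lattice $P$ we have
\begin{equation}\label{eq:H90}
\Ext^1_\Gamma(P,K^\times)=0.
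\end{equation}
Moreover, $K(P,0)^\Gamma$ is the function field of a quasi-trivial torus over $K^\Gamma$,
so it is purely transcendental over $K^\Gamma$.
\end{subsec}

\begin{lemma}[well-known]\label{lem:tower}
Let $(M,\xi)$ be a pair, and let $M_0\subset M$ be a $\Gamma$-sublattice such that $N=M/M_0$ is
torsion-free. Set $K=L(M_0,\xi|_{M_0})$.
\begin{enumerate}
\item[\upshape(i)] There is a class $\eta\in\Ext^1_\Gamma(N,K^\times)$ such that
$L(M',\xi|_{M'})=K(N',\eta|_{N'})$ for every $\Gamma$-sublattice $N'\subset N$ with preimage
$M'\subset M$.
\item[\upshape(ii)] If $N$ is a permutation lattice, then
$X(M,\xi)\sim X(M_0,\xi|_{M_0})\times\A^{\rk N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cE_0\subset\cE$ be the preimage of $M_0$. Take for $\eta$ the push-out of the extension
$1\to\cE_0\to\cE\to N\to0$ along $\cE_0\subset K^\times$. Then $K[N',\eta|_{N'}]$ is a
localization of $L[M',\xi|_{M'}]$, which proves (i). Assertion (ii) follows from (i) and
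\eqref{eq:H90}.
\end{proof}

\begin{lemma}[well-known]\label{lem:common}
If $X(M_1,\xi_1)$ and $X(M_2,\xi_2)$ are stably birational, then there are a pair $(E,\theta)$
and embeddings $M_i\hookrightarrow E$ such that $\theta|_{M_i}=\xi_i$ and $E/M_i$ is a
permutation lattice for $i=1,2$.
\end{lemma}

\begin{proof}
For suitable $r_1$ and $r_2$ the varieties $Y_i=X(M_i,\xi_i)\times\Gm^{r_i}$ have a common dense
open subset $U$. Set $E=L[U]^\times/L^\times$, and let $\theta$ be the class of the extension
$L[U]^\times$. The ring $L[Y_i]$ is factorial, so taking divisors gives an exact sequence
\[
0\to M_i\oplus\Z^{r_i}\to E\to D_i\to0,
\]
where $D_i$ is the permutation lattice on the prime divisors of $Y_{i,L}$ that do not meet $U_L$.
Since $\Ext^1_\Gamma(D_i,\Z)=0$, we obtain $E/M_i\simeq\Z^{r_i}\oplus D_i$.
\end{proof}

\begin{subsec}\label{subsec:st}
Let $\chi$ run over representatives of the Galois conjugacy classes of complex characters of
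$\Gamma$, and set $\cO_\chi=\chi(\Z[\Gamma])$. This is a cyclotomic ring of $p$-power conductor.
We have
\[
\Z[1/p][\Gamma]=\prod\nolimits_\chi\cO_\chi[1/p].
\]
Hence for a finitely generated $\Gamma$-module $F$ we have $F[1/p]=\bigoplus_\chi F_\chi$, where
$F_\chi$ is an $\cO_\chi[1/p]$-module. The unique prime of $\cO_\chi$ over $p$ is principal, so
$\Cl(\cO_\chi[1/p])=\Cl(\cO_\chi)$. Let $\st_\chi(F)\in\Cl(\cO_\chi)$ be the Steinitz class of
$F_\chi$, that is, the determinant of its class in the Grothendieck group. Set
$\st(F)=(\st_\chi(F))_\chi$. We shall use the following properties.
\begin{itemize}
\item The class $\st$ is additive in exact sequences.
\item If $F$ is a cyclic $\Gamma$-module without torsion prime to $p$, then each $F_\chi$ is
free of rank $0$ or $1$, so $\st(F)=0$. In particular, $\st$ vanishes on permutation lattices.
\item Every element of $\Cl(\cO_\chi)$ equals $\st_\chi(\cO_\chi/\fq)$ for infinitely many prime
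ideals $\fq$.
\end{itemize}
If $\Z[\zeta_e]$ is a principal ideal domain, then so are all the rings $\cO_\chi$, and $\st$
vanishes identically. This is the case for the exponents \eqref{eq:list}; see
\cite[Theorem~11.1]{Wa}.
\end{subsec}

\section{Isogenies of degree prime to $p$}\label{sec:isog}

In this section we show that an isogeny of degree prime to $p$ which preserves the Steinitz class
can be replaced by a birational map, after multiplication by $\A^\nu$.

\begin{definition}
Two pairs $(M',\xi')$ and $(M,\xi)$ are \emph{$p'$-isogenous} if there is an embedding
$M'\hookrightarrow M$ of finite index prime to $p$ such that $\xi'=\xi|_{M'}$.
\end{definition}

This relation is clearly transitive. It is also symmetric. Indeed, choose a multiple $n$ of
$[M:M']$ with $n\equiv1\pmod{p|\Gamma|}$. Multiplication by $n$ embeds $M$ into $M'$ with index
prime to $p$. It pulls $\xi'$ back to $n\xi$, and $n\xi=\xi$ because
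$\Ext^1_\Gamma(M,L^\times)=H^1(\Gamma,\Hom(M,L^\times))$ is killed by $|\Gamma|$.

\begin{subsec}
Fix a character $\chi\ne1$, and write $\cO=\cO_\chi$. Let $\zeta_p\in\cO$ be a primitive $p$-th
root of unity, and set $\pi=1-\zeta_p$. The ring $\cO/\pi\cO$ is finite and local. We regard
$\cO$-lattices as $\Gamma$-lattices via $\chi$.

Set $C=\Gamma/\ker\chi$, and let $z\in C$ be the element with $\chi(z)=\zeta_p$. Then
$\cO=\Z[C]/(1+z+\dots+z^{p-1})$, and multiplication by $1-z$ gives an exact sequence
\begin{equation}\label{eq:O}
0\to\cO\to\Z[C]\to\Z[C/\langle z\rangle]\to0.
\end{equation}
It follows that $T_\cO=R_{k_2/k}(R_{k_1/k_2}\Gm/\Gm)$, where $k_1/k$ is the subextension of $L/k$
with group $C$ and $k_2$ is the subfield of $k_1$ fixed by $z$. Thus $T_\cO$ is open in
$R_{k_2/k}\mathbb P^{p-1}$. It is therefore rational, and its dimension is
$\varphi(|C|)\le\varphi(e)$.
\end{subsec}

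\begin{lemma}\label{lem:unit}
Let $K$ be a field on which $\Gamma$ acts faithfully, let $N\ne0$ be an $\cO$-lattice, and let
$\eta\in\Ext^1_\Gamma(N,K^\times)$. Let $u\in\End_\cO(N)$ be such that $\det u$ is congruent
modulo $\pi$ to a unit of $\cO$. Then the fields $K(N,u^*\eta)$ and $K(N,\eta)$ are equivariantly
isomorphic over $K$.
\end{lemma}

\begin{proof}
First we show that $\pi$ kills $\Ext^1_\Gamma(N,K^\times)$. The embedding $\cO\to\Z[C]$ in
\eqref{eq:O}, followed by the projection $\Z[C]\to\cO$, is multiplication by $\pi$. Since $N$ is a
direct summand of a free $\cO$-module, multiplication by $\pi$ on $N$ factors through a
permutation lattice. Now apply \eqref{eq:H90}.

Next we find an automorphism $v$ of $N$ with $v-u\in\pi\End_\cO(N)$. Write
$N=\cO^{r-1}\oplus\fa$, where $\fa\subset\cO$ is an ideal prime to $p$. Then
$N/\pi N=(\cO/\pi\cO)^r$. Every elementary matrix over $\cO/\pi\cO$ lifts to an automorphism of
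$N$, because $\fa$ maps onto $\cO/\pi\cO$ and $\Hom_\cO(\fa,\cO)\supset\cO$. These matrices
generate $\SL_r(\cO/\pi\cO)$, the ring being local. Multiplying one summand of $N$ by a unit of
$\cO$, we can also realize the determinant of $u$ modulo $\pi$. This gives $v$.

We have $u^*\eta=v^*\eta$ by the first step, and $(N,v^*\eta)\simeq(N,\eta)$ since $v$ is an
automorphism.
\end{proof}

The use of a unit of a cyclotomic ring to change the class of a torsor goes back to the work of
Amitsur \cite{Am} and Roquette \cite{Ro} on Severi--Brauer varieties.

\begin{proposition}\label{prop:isog}
If the pairs $(M',\xi')$ and $(M,\xi)$ are $p'$-isogenous and $\st(M')=\st(M)$, then
$X(M',\xi')\approx X(M,\xi)$.
\end{proposition}

\begin{proof}
We may assume that $M'\subset M$ and $\xi'=\xi|_{M'}$. The finite module $D=M/M'$ has order prime
to $p$, so $D=\bigoplus_\chi D_\chi$. By hypothesis $\st(D_\chi)=0$ for every $\chi$. Passing
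through a chain of lattices between $M'$ and $M$, we reduce to the case $D=D_\chi\neq0$ for a
single $\chi$. Write $\cO=\cO_\chi$.

Let $N$ and $M_0$ be the image and the kernel of the projection $M\to M_\chi$. Then $N$ is an
$\cO$-lattice. The map $M\to D$ factors through $N$, so $M_0\subset M'$, and $N'=M'/M_0$ is a
sublattice of $N$ with $N/N'=D$. The $\cO$-lattices $N'$ and $N$ have the same rank and the same
Steinitz class, so they are isomorphic. Thus $N'=u(N)$ for an injective $u\in\End_\cO(N)$, and
$\det u$ is prime to $p$. With $K$ and $\eta$ as in Lemma~\ref{lem:tower}, we have
\[
L(M,\xi)=K(N,\eta),\qquad L(M',\xi')\simeq K(N,u^*\eta).
\]
If $\chi=1$, then $\eta=0$ by \eqref{eq:H90}, and we are done. Let $\chi\ne1$.

\medskip\noindent\emph{Case $\nu=0$.}
The order of $\chi$ is $p$, $4$, $8$ or $9$. By Lemma~\ref{lem:cyclotomic} the map
$\cO^\times\to(\cO/\pi\cO)^\times$ is surjective. Hence Lemma~\ref{lem:unit} applies to $u$, and
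$X(M',\xi')\sim X(M,\xi)$.

\medskip\noindent\emph{Case $\nu=\varphi(e)$.}
Choose $\lambda\in\cO$ with $\lambda\det u\equiv1\pmod\pi$. Apply Lemma~\ref{lem:unit} to the
lattice $N\oplus\cO$, the class $(\eta,0)$ and the endomorphism $u\oplus\lambda$. Since
$(u\oplus\lambda)^*(\eta,0)=(u^*\eta,0)$, we obtain
\[
X(M',\xi')\times T_\cO\sim X(M,\xi)\times T_\cO .
\]
As $T_\cO$ is rational of dimension at most $\nu$, the proposition follows.
\end{proof}

\begin{subsec}\label{subsec:circ}
Every pair $(M,\xi)$ is $p'$-isogenous to a pair $(M',\xi')$ with $\st(M')=0$. Indeed, if
$\st_\chi(M)\ne0$, then $M_\chi\ne0$. Choose a prime $\fq\nmid p$ with
$\st_\chi(\cO_\chi/\fq)=\st_\chi(M)$, and replace $M$ by the kernel of a surjection
$M\to\cO_\chi/\fq$. Doing this for each such $\chi$ gives $M'$.

For $X=X(M,\xi)$ we set
\[
X^\circ=X(M',\xi').
\]
By Proposition~\ref{prop:isog}, the variety $X^\circ$ is well defined up to $\approx$, and it
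depends only on the $p'$-isogeny class of $(M,\xi)$. If $\st(M)=0$, then $X^\circ\approx X$.
We also have $(X\times\Gm)^\circ\approx X^\circ\times\A^1$.
\end{subsec}

\section{Exchanging a generator}\label{sec:exchange}

In this section we describe torsors by families of elements of a $\Gamma$-module, and we
construct the birational map attached to an exchange.

\begin{subsec}\label{subsec:datum}
By a \emph{datum} we mean a triple $(G,G_0,\theta)$, where $G$ is a finitely generated
$\Gamma$-module, possibly with torsion, $G_0\subset G$ is a torsion-free submodule, and
$\theta\in\Ext^1_\Gamma(G_0,L^\times)$.

A \emph{family} is a finite list $\alpha=((a_i,A_i))_i$, repetitions allowed, where $A_i$ is a
subgroup of $\Gamma$ and $a_i\in G^{A_i}$. It defines a permutation lattice and a homomorphism
\[
P_\alpha=\bigoplus\nolimits_i\Z[\Gamma/A_i],\qquad \phi_\alpha\colon P_\alpha\to G,
\]
where $\phi_\alpha$ sends the trivial coset in the $i$-th summand to $a_i$. Every homomorphism
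from a permutation lattice to $G$ arises in this way. The \emph{weight} of $\alpha$ is
\[
w(\alpha)=\sum\nolimits_i[\Gamma:A_i]=\rk P_\alpha .
\]
We set
\[
M_\alpha=\phi_\alpha^{-1}(G_0),\qquad
\xi_\alpha=(\phi_\alpha|_{M_\alpha})^*\theta,\qquad
X_\alpha=X(M_\alpha,\xi_\alpha).
\]
We write $\alpha+(a,A)$ for the family obtained by appending $(a,A)$ to $\alpha$.

The basic example is $G_0=0$. Then $\alpha$ defines a linear representation, of dimension
$w(\alpha)$, of the group of multiplicative type with character module $G$. The torus $X_\alpha$
is a birational model of the quotient of this representation.
\end{subsec}

The next proposition is a form of the no-name lemma for actions with a nontrivial generic
stabilizer. The subgroups $A$ and $B$ in it need not be comparable.

\begin{proposition}\label{prop:exchange}
Let $\alpha$ be a family, and set $G_1=G_0+\phi_\alpha(P_\alpha)$. Let $a\in G^A$ and $b\in G^B$
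be such that $a-b\in G_1$, and assume that $[\Gamma:A]\ge[\Gamma:B]$. Then
\[
X_{\alpha+(a,A)}\sim X_{\alpha+(b,B)}\times\A^{[\Gamma:A]-[\Gamma:B]}.
\]
\end{proposition}

\begin{proof}
Since $\Gamma$ is a $p$-group, $j=[\Gamma:A]/[\Gamma:B]$ is an integer. Let $\beta$ be the family
obtained by appending $j$ copies of $(b,B)$ to $\alpha$. We shall show that
$X_{\alpha+(a,A)}\sim X_\beta$, and then compute $X_\beta$.

\medskip\noindent\emph{Step 1.}
We express the function fields in terms of graded modules. For any family $\delta$, consider the
Laurent polynomial ring
\[
S_\delta=L[G_0\oplus P_\delta,(\theta,0)].
\]
We grade it by $G$, giving the monomials over $(g,m)$ the degree $\phi_\delta(m)-g$. An element
$\gamma\in\Gamma$ maps the part of degree $g$ to the part of degree $\gamma g$. The monomials of
degree $0$ lie over the sublattice $\{(\phi_\delta(m),m)\mid m\in M_\delta\}\simeq M_\delta$, and
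the restriction of $(\theta,0)$ to this sublattice is $\xi_\delta$. Hence $L(M_\delta,\xi_\delta)$
consists of the quotients of homogeneous elements of $S_\delta$ of equal degree.

Let $R$ be the graded ring obtained from $S_\alpha$ by inverting all nonzero homogeneous elements.
Its part of degree $0$ is the field $K=L(M_\alpha,\xi_\alpha)$. The part $R_g$ is one-dimensional
over $K$ for $g\in G_1$, and is zero otherwise. Set
\[
U_a=\bigoplus_{\gamma\in\Gamma/A}R\,x_\gamma,\qquad \deg x_\gamma=\gamma a,
\]
with $\Gamma$ acting semilinearly and permuting the $x_\gamma$. Define $U_b$ in the same way from
$(b,B)$.

We have $S_{\alpha+(a,A)}=S_\alpha[x_\gamma^{\pm1}]$. So the function field of $X_{\alpha+(a,A)}$
over $L$ consists of the quotients of homogeneous elements of equal degree in the symmetric
$R$-algebra of $U_a$. The function field of $X_\beta$ over $L$ is obtained in the same way from
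$U_b^{\oplus j}$. Therefore, to prove that $X_{\alpha+(a,A)}\sim X_\beta$, it suffices to find an
equivariant isomorphism of graded $R$-modules $U_a\simeq U_b^{\oplus j}$.

\medskip\noindent\emph{Step 2.}
We construct this isomorphism. The elements $a$ and $b$ have the same image in $G/G_1$. Let
$g_1,\dots,g_s\in G$ represent the $\Gamma$-orbit of this image. For every $i$ we have
\begin{equation}\label{eq:ranks}
\dim_K(U_a)_{g_i}=[\Gamma:A]/s=j\,[\Gamma:B]/s=\dim_K(U_b^{\oplus j})_{g_i}.
\end{equation}
Set $U=U_a\oplus U_b^{\oplus j}$, and let $\cA$ be the $K$-algebra of degree-preserving
$R$-linear endomorphisms of $U$. Since $U=\bigoplus_iR\otimes_KU_{g_i}$, we have
\[
\cA=\prod\nolimits_{i=1}^s\End_K(U_{g_i}).
\]
The group $\Gamma$ acts on $\cA$ by conjugation, semilinearly over $K$, and it permutes the $s$
simple factors transitively. By Galois descent $\cA=K\otimes_{K^\Gamma}\cA^\Gamma$. A two-sided
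ideal of $\cA^\Gamma$ generates a $\Gamma$-stable ideal of $\cA$, so the algebra $\cA^\Gamma$ is
simple.

The projections $\epsilon$ and $\epsilon'$ of $U$ onto $U_a$ and $U_b^{\oplus j}$ lie in
$\cA^\Gamma$. By \eqref{eq:ranks} the right ideals $\epsilon\cA$ and $\epsilon'\cA$ have the same
dimension over $K$. Hence $\epsilon\cA^\Gamma$ and $\epsilon'\cA^\Gamma$ have the same dimension
over $K^\Gamma$. Being modules over a finite-dimensional simple algebra, they are isomorphic.
Thus there are $x\in\epsilon'\cA^\Gamma\epsilon$ and $y\in\epsilon\cA^\Gamma\epsilon'$ with
$yx=\epsilon$ and $xy=\epsilon'$. The restriction of $x$ to $U_a$ is the required isomorphism.

\medskip\noindent\emph{Step 3.}
Project $M_\beta$ to the last $j-1$ summands $\Z[\Gamma/B]$ of $P_\beta$. This map is surjective,
because any element of one of these summands, minus the same element of the first copy of
$\Z[\Gamma/B]$, lies in $\ker\phi_\beta$. Its kernel is $M_{\alpha+(b,B)}$.
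By Lemma~\ref{lem:tower}(ii),
\[
X_\beta\sim X_{\alpha+(b,B)}\times\A^{(j-1)[\Gamma:B]},
\]
and $(j-1)[\Gamma:B]=[\Gamma:A]-[\Gamma:B]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cancel}}\label{sec:proof}

\begin{subsec}
Fix a datum $(G,G_0,\theta)$. Let $I\subset\Z[\Gamma]$ be the augmentation ideal, and consider the
$\F_p$-vector space
\[
\ov G=G/(G_0+pG+IG).
\]
We say that a family is \emph{spanning} if the images of its elements span $\ov G$, and that it is
a \emph{basis} if they form a basis of $\ov G$. Recall that the ring $\Z_{(p)}[\Gamma]$ is local,
with maximal ideal generated by $p$ and $I$. By Nakayama's lemma, a family $\alpha$ is spanning if
and only if $G/(G_0+\phi_\alpha(P_\alpha))$ is finite of order prime to $p$.
\end{subsec}

\begin{lemma}\label{lem:step}
Assume that the families $\alpha+(a,A)$ and $\alpha+(b,B)$ are both spanning, and that
$[\Gamma:A]\ge[\Gamma:B]$. Then
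\[
X^\circ_{\alpha+(a,A)}\approx X^\circ_{\alpha+(b,B)}\times\A^{[\Gamma:A]-[\Gamma:B]}.
\]
\end{lemma}

\begin{proof}
We modify the families and the datum, without changing the $p'$-isogeny classes of the two pairs,
until Proposition~\ref{prop:exchange} applies and both Steinitz classes vanish.
Set $G_1=G_0+\phi_\alpha(P_\alpha)$ and $Q=G/G_1$.

\medskip\noindent\emph{Step 1.}
The module $Q\otimes\Z_{(p)}$ is generated by the image of $a$, and also by the image of $b$. Two
generators of a cyclic module over a local ring differ by a unit. Clearing denominators, we find
$u\in\Z[\Gamma]$ invertible in $\Z_{(p)}[\Gamma]$, and an integer $n$ prime to $p$, such that
$ua-nb\in G_1$. Multiply $u$ and $n$ by an integer prime to $p$ that kills the prime-to-$p$ torsion
of $Q$. Then the submodule $Q'\subset Q$ generated by the common image of $ua$ and $nb$ has no
torsion prime to $p$. Hence $\st(Q')=0$.

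Since $\Gamma$ is abelian, $ua$ is fixed by $A$. The endomorphism $\mathrm{id}\oplus u$ of
$P_\alpha\oplus\Z[\Gamma/A]$ is injective, with finite cokernel of order prime to $p$, and
\[
\phi_{\alpha+(a,A)}\circ(\mathrm{id}\oplus u)=\phi_{\alpha+(ua,A)}.
\]
So the pairs attached to $\alpha+(ua,A)$ and $\alpha+(a,A)$ are $p'$-isogenous. The same holds for
$\alpha+(nb,B)$ and $\alpha+(b,B)$. Replacing $a$ by $ua$ and $b$ by $nb$, we may assume that
$a-b\in G_1$. The exact sequence
\[
0\to M_\alpha\to M_{\alpha+(a,A)}\to\Z[\Gamma/A]\to Q'\to0
\]
and its analogue for $b$ show that now
\begin{equation}\label{eq:st}
\st(M_{\alpha+(a,A)})=\st(M_\alpha)=\st(M_{\alpha+(b,B)}).
\end{equation}

\medskip\noindent\emph{Step 2.}
We reduce to the case $\st(M_\alpha)=0$. For each $\chi$ with $\st_\chi(M_\alpha)\ne0$, choose a
prime $\fq_\chi$ of $\cO_\chi$ with $\st_\chi(\cO_\chi/\fq_\chi)=\st_\chi(M_\alpha)$. We take it to
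divide neither $p$ nor the order of the torsion of $P_\alpha/M_\alpha$. Then
$(M_\alpha)_\chi/\fq_\chi$ is a nonzero subspace of $(P_\alpha)_\chi/\fq_\chi$, and we choose a
linear form on the latter which does not vanish on the former. Together these forms give a
homomorphism
\[
\psi\colon P_\alpha\to D:=\bigoplus\nolimits_\chi\cO_\chi/\fq_\chi
\]
such that $\psi(M_\alpha)=D$ and $\st(D)=\st(M_\alpha)$.

Replace $G$ by $G\oplus D$, keeping $G_0$ and $\theta$. Replace $\phi_\alpha$ by
$(\phi_\alpha,\psi)$, and $a$, $b$ by $(a,0)$, $(b,0)$. Since $\psi(M_\alpha)=D$, the new module
$G_1$ is the direct sum of the old one and $D$. So $Q$ and $Q'$ do not change, and we still have
$a-b\in G_1$ and \eqref{eq:st}. Each of the three lattices in \eqref{eq:st} is replaced by the
kernel of a homomorphism to $D$, with the restricted extension class. Thus the $p'$-isogeny classes
of the pairs do not change. The new lattice $M_\alpha$ is the kernel of a surjection of the old one
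onto $D$, so its Steinitz class vanishes.

\medskip\noindent\emph{Step 3.}
By \eqref{eq:st}, the varieties $X_{\alpha+(a,A)}$ and $X_{\alpha+(b,B)}$ obtained after these
modifications may serve as the two varieties $X^\circ$ in the statement. It remains to apply
Proposition~\ref{prop:exchange}.
\end{proof}

\begin{theorem}\label{thm:families}
Let $\alpha$ and $\beta$ be spanning families for the same datum. If $w(\alpha)=w(\beta)$, then
$X^\circ_\alpha\approx X^\circ_\beta$.
\end{theorem}

\begin{proof}
Let $\omega$ be the concatenation of $\alpha$ and $\beta$. Among the subfamilies of $\omega$ that
are bases, choose one of minimal weight, say $\mu$. It suffices to prove that
\begin{equation}\label{eq:min}
X^\circ_\delta\approx X^\circ_\mu\times\A^{w(\delta)-w(\mu)}
\end{equation}
for every spanning subfamily $\delta$ of $\omega$.

Suppose that $\delta=\delta'+(a,A)$ with $\delta'$ spanning. Apply Lemma~\ref{lem:step} with
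$(b,B)=(0,\Gamma)$. Since $X_{\delta'+(0,\Gamma)}=X_{\delta'}\times\Gm$, we obtain
$X^\circ_\delta\approx X^\circ_{\delta'}\times\A^{[\Gamma:A]}$. Hence we may assume that $\delta$
is a basis.

We argue by induction on the number of members of $\delta$ outside $\mu$, using the symmetric
exchange property of bases. If there are no such members, then $\delta=\mu$. Otherwise let $(a,A)$
be one of them. Denote images in $\ov G$ by a bar, and write
$\ov a=\sum_{c\in\mu}\lambda_c\ov c$. Let $f$ be the linear form on $\ov G$ equal to $1$ on $\ov a$
and to $0$ on the other members of $\delta$. Since $\sum_c\lambda_cf(\ov c)=1$, some member $(b,B)$
of $\mu$ satisfies
\[
\lambda_b\ne0\quad\text{and}\quad f(\ov b)\ne0.
\]
By the first condition, replacing $(b,B)$ by $(a,A)$ in $\mu$ gives a basis. By the minimality of
$w(\mu)$, it follows that $[\Gamma:A]\ge[\Gamma:B]$. By the second condition, $(b,B)$ is not a
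member of $\delta$, and replacing $(a,A)$ by $(b,B)$ in $\delta$ gives a basis $\delta'$.
Lemma~\ref{lem:step} yields
\[
X^\circ_\delta\approx X^\circ_{\delta'}\times\A^{w(\delta)-w(\delta')}.
\]
The basis $\delta'$ has fewer members outside $\mu$ than $\delta$, and \eqref{eq:min} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
Write $X_i=X(M_i,\xi_i)$. Let $(E,\theta)$ be as in Lemma~\ref{lem:common}, and set $P_i=E/M_i$.
Since $P_1$ and $P_2$ are permutation lattices, we have $\st(M_2)=\st(E)=\st(M_1)=0$.

Choose a flasque resolution $0\to E\to P\to F\to0$. As $\Ext^1_\Gamma(F,P_i)=0$, the projection
$E\to P_i$ extends to a homomorphism $\rho_i\colon P\to P_i$. Consider the datum
\[
G=P\oplus P_1\oplus P_2,\qquad G_0=E\oplus0\oplus0,\qquad\theta,
\]
and the families $\alpha_1$ and $\alpha_2$ given by the homomorphisms
\begin{align*}
P\oplus P_2&\to G,&(x,y)&\mapsto(x,\rho_1(x),y),\\
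P\oplus P_1&\to G,&(x,y)&\mapsto(x,y,\rho_2(x)).
\end{align*}
The preimage of $G_0$ under the $i$-th homomorphism is $E\cap\ker\rho_i=M_i$, and the induced map
$M_i\to G_0$ is the given embedding. Hence $X_{\alpha_i}=X_i$. Since $\rho_i(E)=P_i$, the lattice
$P_{\alpha_i}$ maps onto $G/G_0$. So $\alpha_i$ is spanning, and
\[
w(\alpha_i)=\rk(G/G_0)+\dim X_i .
\]
The two weights are equal, so Theorem~\ref{thm:families} gives $X_1^\circ\approx X_2^\circ$. Since
$\st(M_i)=0$, we conclude that $X_1\approx X_2$.

Finally, for the exponents \eqref{eq:list} we have $\nu=0$, and $\st$ vanishes identically.
\end{proof}

\section{Proofs of Theorems~\ref{thm:rational} and~\ref{thm:class}}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Apply Theorem~\ref{thm:cancel} to $X_1=\Gm^{\dim T}$ and $X_2=T$. Here $M_1$ is a permutation
lattice, so $\st(M_1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
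By Theorem~\ref{thm:stable}, (a) implies (b). Assume (b). We add $P'$ to the last two terms of the
flasque resolution for $T_1$, and $P''$ to the last two terms of the resolution for $T_2$. Thus we
may assume that $F_1\otimes\Z_p\simeq F_2\otimes\Z_p$. The group $\Hom_\Gamma(F_2,F_1)$ is dense in
$\Hom_\Gamma(F_2\otimes\Z_p,F_1\otimes\Z_p)$, so there is an embedding $F_2\hookrightarrow F_1$ of
finite index prime to $p$. The two resolutions now define spanning families $\alpha_1$ and
$\alpha_2$ for the datum $(F_1,0,0)$, with $X_{\alpha_i}=T_i$ and $w(\alpha_i)=\rk F_1+\dim T_i$.
Since $\nu=0$ and $\st$ vanishes identically, Theorem~\ref{thm:families} gives $T_1\sim T_2$.

If $T_1$ is rational, then $F_1$ is a direct summand of a permutation lattice by
Theorem~\ref{thm:stable}. Conversely, assume that $F_1$ is such a summand. The modules
$\Z_p[\Gamma/A]$ are cyclic over the local ring $\Z_p[\Gamma]$, hence indecomposable. By the
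Krull--Schmidt theorem, $F_1\otimes\Z_p$ is a direct sum of such modules. So (b) holds for $T_1$
and $T_2=\Gm^{\dim T_1}$, and $T_1$ is rational.
\end{proof}

We give two applications. The first one is a form of Amitsur's conjecture for products of
Severi--Brauer varieties.

\begin{corollary}\label{cor:SB}
Let $L/k$ be an abelian $p$-extension whose exponent is $p$, $4$, $8$ or $9$. Let
$\Delta_1,\dots,\Delta_m$ and $\Delta'_1,\dots,\Delta'_n$ be central simple $k$-algebras, each of
which contains a maximal \'etale subalgebra split by $L$. Then $\prod_i\SB(\Delta_i)$ and
$\prod_j\SB(\Delta'_j)$ are birational if and only if they have the same dimension and the two
lists of algebras generate the same subgroup of $\Br(k)$.
\end{corollary}

\begin{proof}
By Amitsur's theorem \cite{Am}, the subgroup generated by a list is the kernel of the map from
$\Br(k)$ to the Brauer group of the function field of the corresponding product. This proves the
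necessity. Conversely, if the subgroups coincide, then each of the two products becomes a product
of projective spaces over the function field of the other. So they are stably birational.

If $k'\subset\Delta$ is a maximal \'etale subalgebra, then the torus $R_{k'/k}\Gm/\Gm$ acts on
$\SB(\Delta)$, and its open orbit is a torsor. The character lattice of this torus is the kernel of
a surjection from a permutation lattice onto $\Z$, so its Steinitz class vanishes. Now apply
Theorem~\ref{thm:cancel}.
\end{proof}

\begin{corollary}\label{cor:quotient}
Let $S$ be a $k$-group of multiplicative type split by an abelian $p$-extension $L/k$ whose
exponent is as in \eqref{eq:list}. If $V$ and $V'$ are faithful representations of $S$ of the same
dimension, then the fields $k(V)^S$ and $k(V')^S$ are isomorphic over $k$.
\end{corollary}

\begin{proof}
Let $G$ be the character module of $S$. By Galois descent, $V^*\otimes_kL$ has a basis of weight
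vectors permuted by $\Gamma$. Their weights define a family $\alpha$ for the datum $(G,0,0)$, with
$w(\alpha)=\dim V$ and $k(V)^S=k(X_\alpha)$. This family is spanning, because $V$ is faithful. The
same holds for $V'$. Apply Theorem~\ref{thm:families}.
\end{proof}

\appendix
\section{Appendix: Some units in cyclotomic rings}\label{app}

\begin{lemma}\label{lem:cyclotomic}
Let $\zeta$ be a root of unity whose order is a prime $p$, or one of the numbers $4$, $8$, $9$
(with $p=2,2,3$, respectively). Set $\cO=\Z[\zeta]$ and $\pi=1-\zeta_p$. Then the map
$\cO^\times\to(\cO/\pi\cO)^\times$ is surjective.
\end{lemma}

\begin{proof}
For $a\geq1$ prime to $p$, the element $1+\zeta+\dots+\zeta^{a-1}$ is a unit of $\cO$. If $\zeta$
has order $p^t$, then $\cO/\pi\cO=\F_p[x]/(x^{p^{t-1}})$, where $\zeta$ maps to $1+x$.

\medskip\noindent\emph{Order $p$.}
The unit $1+\zeta+\dots+\zeta^{a-1}$ maps to $a\in\F_p^\times$.

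\medskip\noindent\emph{Order $4$.}
The group $(\F_2[x]/(x^2))^\times$ is generated by $1+x$.

\medskip\noindent\emph{Order $8$.}
The group $(\F_2[x]/(x^4))^\times$ has order $8$. The image of $\zeta$ generates the subgroup
$\{1,\ 1+x,\ 1+x^2,\ 1+x+x^2+x^3\}$. The unit $1+\zeta+\zeta^2$ maps to $1+x+x^2$, which lies
outside this subgroup.

\medskip\noindent\emph{Order $9$.}
The group $(\F_3[x]/(x^3))^\times$ is the product of $\{\pm1\}$ and a group of order $9$. The image
of $\zeta$ generates the subgroup $\{1,\ 1+x,\ 1-x+x^2\}$ of the latter. The unit $-(1+\zeta)$ maps
to $1-x$, which lies in the group of order $9$ but outside this subgroup.
\end{proof}

\begin{remark}
The lemma fails for $\zeta$ of order $16$. In this case $\cO/\pi\cO=\F_2[z]/(z^8-1)$ has $128$
units, of which $16$ are fixed by $z\mapsto z^{-1}$. Every unit of $\cO$ is a power of $\zeta$ times
a real unit, so the image of $\cO^\times$ has order at most $64$. Lemma~\ref{lem:cyclotomic} is
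used only in Proposition~\ref{prop:isog}, and this is the only source of the extra variables in
Theorems~\ref{thm:rational} and~\ref{thm:cancel}.
\end{remark}

\end{document}
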